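\documentclass{amsart}
\usepackage{amssymb,enumerate,fullpage}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\oH}{\operatorname{H}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

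\begin{document}

\title{Low degree multisections of conic bundles over the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a standard conic bundle over $\bP^2$ with very general discriminant of degree $d$, every multisection of degree at most $(d/450)^{1/4}$ is of general type. Hence for every $n$ there are conic bundles with no rational multisection of degree at most $n$, a statement previously known for $n=2$. We give applications to fibrations with nonsplit fibers, to Brauer groups, and to geometrically rational surfaces over $\C(t)$.
\end{abstract}

\maketitle

\section{Introduction}

This paper establishes the following restriction on the surfaces that can lie in a general conic bundle.

\begin{theorem}\label{thm:main}
Let $X\to\bP^2$ be a standard conic bundle over $\C$ whose discriminant is a very general curve of degree $d$. Let $S\subset X$ be a multisection of degree $n$. If
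\[
d\ \ge\ 450\,n^4,
\]
then $S$ is of general type, and $p_g(S)>d/(450\,n^4)$. In particular, $X$ has no rational multisection of degree at most $(d/450)^{1/4}$.
\end{theorem}

A conic bundle $X\to\bP^2$ is \emph{standard} if $X$ is a smooth projective threefold, all fibers are plane conics, and the preimage of every irreducible curve is irreducible. When the discriminant $\Delta$ is smooth, the lines in the singular fibers are parametrized by a connected \'etale double cover of $\Delta$, and every such cover of a smooth plane curve occurs; see \cite{AM,Prokhorov}. A \emph{multisection} of degree $n$ is an integral surface in $X$ which maps onto $\bP^2$ with degree $n$.

These threefolds are rationally connected. For $d\ge 6$ they are irrational \cite{Beauville}, and the very general ones are not stably rational \cite{HKT}. By a criterion of Enriques, $X$ is unirational if and only if it has a rational multisection. Such multisections exist when $d$ is small \cite{KollarMella}. Iskovskikh conjectured that some conic bundles have none, which would produce rationally connected varieties that are not unirational.

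The closest earlier work is that of Diller, Ji and Riedl \cite{DJR}, who took the first step toward this conjecture by ruling out rational multisections of degree two. To our knowledge no degree $n\ge3$ had been excluded. Theorem \ref{thm:main} treats every fixed degree, with a bound on $d$ that is polynomial in $n$, and it also excludes ruled, elliptic, abelian and K3 multisections. For other obstructions to the existence of special surfaces in rationally connected varieties, see \cite{BS,BR,KollarCY}.

\begin{remark}\label{rem:short}
Theorem \ref{thm:main} does not prove Iskovskikh's conjecture. For a given $X$ it says nothing about multisections of degree larger than $(d/450)^{1/4}$. We have not tried to optimize the constant or the exponent.
\end{remark}

The conic bundle enters only through the double cover of $\Delta$. What we actually prove is a form of Hilbert irreducibility, in which a single curve works for all covers of the plane of low degree and low complexity. To state it, let $F$ be a finite extension of $F_0=\C(\bP^2)$, and write $p_g(F)$ for the geometric genus of a smooth projective model. Set
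\[
a(F)=\begin{cases}\max\{1,p_g(F)\}&\text{if $F$ is of general type,}\\ 1&\text{otherwise.}\end{cases}
\]
We say that $F$ is \emph{$d$-small} if $450\,a(F)\,[F:F_0]^4\le d$.

\begin{theorem}\label{thm:main2}
Let $\Delta\subset\bP^2$ be a very general curve of degree $d$. Let $\pi\colon S\to\bP^2$ be a surjective morphism from a smooth projective surface whose function field is $d$-small. Then
\begin{enumerate}[(1)]
\item exactly one component $\Gamma$ of $\pi^*\Delta$ dominates $\Delta$, and it has multiplicity one, and
\item the normalization $\Gamma^\nu\to\Delta$ does not factor through a connected \'etale cover of $\Delta$ of degree greater than one.
\end{enumerate}
\end{theorem}

The cover is chosen after $\Delta$, and its branch curve can have arbitrarily large degree $b$ even when $S$ is rational and $\deg\pi$ is fixed. So the covers in Theorem \ref{thm:main2} do not form a bounded family, and Bertini's theorem does not apply. Some generality assumption on $\Delta$ is needed; see Example \ref{ex:special}.

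The proof compares two counts. The log algebraic hyperbolicity theorem of Chen \cite{Chen} and Pacienza--Rousseau \cite{PR} shows that, of the roughly $db$ intersections of $\pi^*\Delta$ with the ramification divisor, only $O(b)$ occur at singular points of $\pi^*\Delta$. If the theorem fails, the Hodge index theorem on a component of $S\times_{\bP^2}S$ shows that a fixed proportion of them do. The Hodge index theorem was applied to preimages of curves by Nori \cite{Nori}, and to fiber products of generic covers of the plane by Kulikov \cite{Kulikov}. Our covers have arbitrary monodromy and arbitrary singularities, and we need error terms that are linear in $b$. We obtain them from the Lefschetz trace formula (Proposition \ref{prop:corr}).

\subsection{Applications}
In this subsection $\Delta\subset\bP^2$ is a very general curve of degree $d$.

\subsubsection{Fibrations with a nonsplit fiber}
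The following statement contains Theorem \ref{thm:main}, and allows fibers of any dimension.

\begin{corollary}\label{cor:fibration}
Let $f\colon X\to\bP^2$ be a surjective morphism from a smooth projective variety. Suppose that for each component $V$ of $f^*\Delta$ which dominates $\Delta$ and has multiplicity one, the extension $\C(V)/\C(\Delta)$ contains the function field of a connected \'etale cover of $\Delta$ of degree greater than one. Then the generic fiber of $f$ has no point over any $d$-small extension of $F_0$.
\end{corollary}

\subsubsection{Splitting fields of Brauer classes}
Theorem \ref{thm:main2} handles all \'etale covers of $\Delta$ at once, so it applies to Brauer classes of any order.

\begin{corollary}\label{cor:brauer}
For every $d$-small extension $F/F_0$, the restriction map $\Br(\bP^2\smallsetminus\Delta)\to\Br(F)$ is injective.
\end{corollary}

\subsubsection{Surfaces over $\C(t)$}
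Over a field of characteristic not $2$, a conic bundle over $\bP^1$ with a rational point and at most seven singular fibers is unirational \cite{KollarMella}, so it contains a rational curve dominating $\bP^1$. When the number of singular fibers grows, the degree of such a curve cannot remain bounded, even over a $C_1$ field.

\begin{corollary}\label{cor:surface}
For every $N\ge1$ there is a smooth projective conic bundle surface $Y\to\bP^1_{\C(t)}$, with $450N^4$ singular geometric fibers and with Zariski dense rational points, such that every geometrically integral curve in $Y$ which dominates $\bP^1$ with degree at most $N$ has geometric genus at least two.
\end{corollary}

\subsection{Conventions}
We work over $\C$. A very general plane curve is one outside a countable union of proper closed subsets of its linear system. The only properties of such a curve that we use are its smoothness and Theorem \ref{thm:chen}. Birational invariants of a singular surface are those of a resolution. For an integral curve $C$ we write $C^\nu$ for its normalization and $g(C)$ for its geometric genus. The singular locus of a divisor is that of the associated scheme, so it contains all multiple components. We use the standard theory of surfaces as in \cite{BHPV}.

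\section{Covers of the plane and their correspondences}\label{sec:covers}

This section collects numerical estimates that do not involve the curve $\Delta$. Fix an extension $F/F_0$ of degree $n\ge2$ and put $a=a(F)$. Let $\pi\colon S\to\bP^2$ be the minimal resolution of the normalization of $\bP^2$ in $F$, so that $\pi$ contracts no $(-1)$-curve. Let $H$ be the pullback of the class of a line, and let
\[
R\sim K_S+3H
\]
be the ramification divisor, that is, the effective divisor of the Jacobian of $\pi$. Every contracted curve appears in $R$. A curve which is not contracted and has ramification index $e$ appears with multiplicity $e-1\le n-1$.

Set $b=R\cdot H$. The preimage $C$ of a general line $\ell$ is smooth and connected, and adjunction gives $b=2g(C)-2+2n$. Thus $b$ is the total ramification of $C\to\ell$, and $b\ge2$.

\subsection{The ramification divisor}

\begin{lemma}\label{lem:bounds}
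The divisor $R$ is nef. Moreover:
\begin{enumerate}[(1)]
\item $R^2\le 9ab$,
\item the sum of the Betti numbers of $S$ is at most $18ab$, and
\item the sum of the geometric genera of the components of $R$ is at most $10ab$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $R\cdot C<0$ for an integral curve $C$. Then $C^2<0$ because $R$ is effective, and $K_S\cdot C<0$ because $H$ is nef. So $C$ is a $(-1)$-curve. It is not contracted, hence $R\cdot C=-1+3H\cdot C>0$, a contradiction.

Next we check that $p_g\le ab$. This is clear if $S$ is of general type or if $p_g\le1$. Otherwise the image of the canonical map is a curve, and the moving part of $|K_S|$ is a sum of at least $p_g-1$ moving curves. Each of these has positive degree against $H$, so $p_g\le 1+K_S\cdot H\le b$.

If $S$ is not of general type then $K_S^2\le9$. If it is, the Bogomolov--Miyaoka--Yau inequality gives $K_S^2\le9\chi(\cO_S)\le9(1+p_g)$. In both cases $K_S^2\le18a$. Since $n\ge 2$ and $b\ge2$,
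\[
0\le R^2=K_S^2+6b-9n\le 6b+18(a-1)\le9ab.
\]
This proves (1), and it also shows that $-K_S^2\le6b-18$. Let $q$ be the irregularity. By Noether's formula, the sum of the Betti numbers is
\[
c_2(S)+8q=12(1-q+p_g)-K_S^2+8q\le12+12p_g+6b-18\le18ab.
\]

The sum in (3) is at most $h^1(\cO_R)$, and
\[
h^1(\cO_R)\le q+h^0(K_S+R)\le q+h^0(K_S+R+H).
\]
As $R+H$ is nef and big, Kawamata--Viehweg vanishing and Riemann--Roch give $h^0(K_S+R+H)=\chi(\cO_S)+R^2-n$. Therefore $h^1(\cO_R)\le1+p_g+R^2-n\le10ab$.
\end{proof}

Since $R$ is nef, we have
\begin{equation}\label{eq:sub}
R\cdot A\le R^2\le 9ab\qquad\text{for every divisor } 0\le A\le R.
\end{equation}

\subsection{Correspondences}

Let $W=S\times_{\bP^2}S$. It has dimension at most two and is locally cut out in $S\times S$ by two equations. So it is a local complete intersection of pure dimension two.

\begin{definition}\label{def:corr}
Take an irreducible component of $W$ which dominates $\bP^2$ and is not the diagonal, and let $Z_1$ be the minimal resolution of its normalization. Let $Z\to Z_1$ be obtained by successively blowing up points at which the ideal of the preimage of the diagonal of $S\times S$ is not principal, until this ideal defines a Cartier divisor $E$. We call $Z$ a \emph{correspondence} of $\pi$.
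\end{definition}

The two projections $p_1,p_2\colon Z\to S$ have the same degree $k=k_Z$, and $\sum_Zk_Z=n-1$. We put $R_i=p_i^*R$ and $H_Z=p_1^*H=p_2^*H$. The \emph{weight} of $Z$ is
\[
\lambda=\lambda_Z=\frac{E\cdot H_Z}{R_1\cdot H_Z}=\frac{E\cdot H_Z}{kb}.
\]

\begin{lemma}\label{lem:weight}
Some correspondence has weight at least $1/n$.
\end{lemma}

\begin{proof}
Let $C\to\ell$ be the restriction of $\pi$ to a general line. The preimages of $\ell$ in the various $Z$ together form the normalization of the off-diagonal part of $C\times_\ell C$. Near a ramification point $w\mapsto w^e$, this part consists of the $e-1$ branches $(w,\zeta w)$ with $\zeta^e=1$ and $\zeta\ne1$. Each of them is transverse to the diagonal. Hence $\sum_ZE\cdot H_Z=b$, that is, $\sum_Zk_Z\lambda_Z=1$. Now use $\sum_Zk_Z=n-1$.
\end{proof}

\begin{lemma}\label{lem:E}
On every correspondence we have $E\le R_1$.
\end{lemma}

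\begin{proof}
Work near a point of $E$, in local analytic coordinates on $S$ and on $\bP^2$. The ideal $\cI$ of $E$ is generated by the two entries of the vector $h=p_2-p_1$. Expanding the identity $\pi\circ p_2=\pi\circ p_1$ shows that the entries of $d\pi(p_1)\,h$ lie in $\cI^2$. Multiplying by the adjugate matrix, we get $\det d\pi(p_1)\cdot\cI\subset\cI^2$. As $\cI$ is invertible, $\det d\pi(p_1)\in\cI$.
\end{proof}

The class $E-\lambda R_1$ is orthogonal to $H_Z$, so its square is nonpositive. The next proposition bounds this square linearly in $b$.

\begin{proposition}\label{prop:corr}
On every correspondence, $-(E-\lambda R_1)^2\le36\,kab$.
\end{proposition}

\begin{proof}
Let $L$ be the intersection number of $(p_1,p_2)_*[Z]$ with the diagonal of $S\times S$. The normal bundle of the diagonal is $T_S$, and the Segre class of $E$ in $Z$ is $E-E^2$. So \cite[Proposition 6.1(a)]{Fulton} and the Lefschetz trace formula give
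\begin{equation}\label{eq:lef}
-p_1^*K_S\cdot E-E^2=L=\sum_{i=0}^4(-1)^i\Tr\bigl(p_{1*}p_2^*\mid\oH^i(S,\C)\bigr).
\end{equation}

We claim that all eigenvalues of $p_{1*}p_2^*$ have absolute value at most $k$. This is clear for $i=0,4$. On $\oH^{1,0}(S)$ consider the Hermitian form $\sqrt{-1}\int\omega\wedge\overline\omega\wedge H$. It is positive definite, since $H$ is represented by a semipositive form which is positive on a dense open set. On $\oH^2(S,\C)$ take the Hermitian intersection form and change its sign on the orthogonal complement of $H$ in $\oH^{1,1}$. The result is positive definite by the Hodge index theorem. Define forms on the cohomology of $Z$ in the same way, using $H_Z$. Because $p_1^*H=p_2^*H=H_Z$, both $p_1^*$ and $p_2^*$ multiply norms by $\sqrt k$, and $p_{1*}$ is the adjoint of $p_1^*$. This proves the claim for $i=2$ and, after complex conjugation, for $i=1$. On $\oH^3$ our operator is the transpose of $p_{2*}p_1^*$ acting on $\oH^1$, so the claim holds there as well.

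By Lemma \ref{lem:bounds}(2) it follows that $L\le18kab$. Since $R_1$ is nef, Lemma \ref{lem:E} gives
\[
p_1^*K_S\cdot E\le R_1\cdot E\le R_1^2=kR^2\le9kab.
\]
Hence $-E^2\le27kab$ by \eqref{eq:lef}. Finally, as $\lambda\ge0$,
\[
-(E-\lambda R_1)^2=-E^2+2\lambda R_1\cdot E-\lambda^2R_1^2\le-E^2+(2\lambda-\lambda^2)R_1^2\le36kab.\qedhere
\]
\end{proof}

We also need an upper bound for the canonical class of $Z$.

\begin{lemma}\label{lem:canonical}
Let $T\subset Z$ be an integral curve such that $p_1(T)$ is a curve not contained in $R$. Then
\[
(K_Z+3H_Z)\cdot T\le(2R_1+R_2)\cdot T.
\]
\end{lemma}

\begin{proof}
By adjunction, $\omega_W$ is the line bundle of class $p_1^*K_S+p_2^*K_S+3p_1^*H$. Duality for finite morphisms shows that the canonical divisor of the normalization of our component of $W$ is the pullback of $\omega_W$ minus an effective conductor divisor, which lies over $\Sing W$. The class $K_{Z_1}$ is nef over this normalization. So the negativity lemma \cite[Lemma 3.39]{KollarMori} shows that $K_{Z_1}$ is again the pullback of $\omega_W$ minus an effective divisor.

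The divisor $K_{Z/Z_1}$ is the sum of the total transforms of the exceptional curves of the blow-ups in Definition \ref{def:corr}. On the other hand, $E$ is the pullback of an effective divisor on $Z_1$ plus a combination of these total transforms with positive integer coefficients. Thus $K_{Z/Z_1}\le E$. Altogether,
\[
K_Z+3H_Z+\Theta\sim R_1+R_2+E,
\]
where $\Theta$ is effective and each of its components maps either to a point of $W$ or into $\Sing W$.

The map $\pi$ is \'etale at the generic point of $p_1(T)$. So the second projection $W\to S$ is \'etale at the generic point of the image of $T$, and $T$ is not a component of $\Theta$. Nor is it a component of the effective divisor $R_1-E$. The inequality follows.
\end{proof}

\section{The preimage of a very general curve}\label{sec:curve}

In this section we estimate how the ramification divisor meets the preimage of $\Delta$. Our input is the following theorem.

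\begin{theorem}[Chen \cite{Chen}, Pacienza--Rousseau \cite{PR}]\label{thm:chen}
Let $\Delta\subset\bP^2$ be a very general curve of degree $d\ge5$. For every integral plane curve $C\ne\Delta$, with normalization map $\nu\colon C^\nu\to\bP^2$,
\[
2g(C)-2+\#\nu^{-1}(\Delta)\ \ge\ (d-4)\deg\nu^*\cO(1).
\]
\end{theorem}

By the Riemann--Hurwitz formula for punctured curves, the same inequality holds for every nonconstant map $\nu$ from a smooth projective curve to $\bP^2$ whose image is not $\Delta$.

We keep the notation of Section \ref{sec:covers}, fix a smooth curve $\Delta$ satisfying Theorem \ref{thm:chen}, and put $D=\pi^*\Delta$. Two elementary facts will be used repeatedly.

First, a local equation of $\Delta$ is part of a coordinate system. So a curve of multiplicity $e$ in $D$ has multiplicity at least $e-1$ in $R$. Write $D=D_1+D_2$, where $D_2$ is the part of $D$ supported on $R$. Then
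\begin{equation}\label{eq:D2}
D_2\le2R,
\end{equation}
and $D_1$ is the sum of the components of $D$ which dominate $\Delta$ and have multiplicity one.

Second, let $Y$ be a smooth projective surface mapping to $\bP^2$, and let $H_Y$ be the pullback of a line. If an integral curve $C\subset Y$ maps onto $\Delta$ with degree $m$, then $H_Y\cdot C=md$ and $2p_a(C)-2\ge md(d-3)$. By adjunction,
\begin{equation}\label{eq:adj}
C^2\ge md^2-(K_Y+3H_Y)\cdot C.
\end{equation}

\subsection{Intersections at singular points}

\begin{proposition}\label{prop:sing}
For every component $\Gamma$ of $D_1$,
\[
\sum_{x\in\Sing D}(\Gamma\cdot R)_x\le71\,nab.
\]
\end{proposition}

\begin{proof}
Write $R=\sum r_CC=R_c+R_\Delta+R_t$, where $R_c$ consists of the contracted curves, $R_\Delta$ of the curves dominating $\Delta$, and $R_t$ of the remaining ones. We bound the three contributions in turn.

Let $C$ be a component of $R_t$. The pullback of $D$ to $C^\nu$ is a divisor $\sum\mu_yy$ of degree $d\,H\cdot C$, and Theorem \ref{thm:chen} gives $\sum(\mu_y-1)\le4H\cdot C+2g(C)$, the sum being over its support. Every point $y$ above $\Sing D$ has $\mu_y\ge2$, and so $\mu_y\le2(\mu_y-1)$. Since $\Gamma\le D$, we obtain
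\[
\sum_{x\in\Sing D}(\Gamma\cdot C)_x\le8H\cdot C+4g(C).
\]
Multiply by $r_C\le n$ and sum over $C$. By Lemma \ref{lem:bounds}(3), the contribution of $R_t$ is at most $8b+40nab\le44nab$.

Let $C$ be a component of $R_\Delta$, of degree $m$ over $\Delta$ and of multiplicity $e\le n$ in $D$. By \eqref{eq:adj},
\[
\Gamma\cdot C\le(D-eC)\cdot C=md^2-eC^2\le e\,R\cdot C\le n\,R\cdot C.
\]
So $\Gamma\cdot R_\Delta\le n\,R\cdot R_\Delta\le9nab$ by \eqref{eq:sub}.

Finally, put $R_h=R-R_c$, and let $D_c$ be the contracted part of $D$. We have $D\cdot R_c=0$, and $D_c\le2R_c$ by \eqref{eq:D2}. As $R$ is nef,
\[
\Gamma\cdot R_c\le(D-D_c)\cdot R_c=D_c\cdot R_h-D_c\cdot R\le2R_c\cdot R_h.
\]
A component $C$ of $R_h$ has $H\cdot C\ge1$, so $-C^2\le2+K_S\cdot C\le R\cdot C$. Summing over these components gives $-R_h^2\le\sum r_C^2\,R\cdot C\le(n-1)R\cdot R_h$. Hence
\[
R_c\cdot R_h=R\cdot R_h-R_h^2\le n\,R\cdot R_h\le9nab,
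\]
and $\Gamma\cdot R_c\le18nab$. The three bounds add up to $71nab$.
\end{proof}

\subsection{A component with many intersections}

For a component $\Gamma$ of $D$ which dominates $\Delta$, set
\[
\rho(\Gamma)=\frac{R\cdot\Gamma}{\deg(\Gamma\to\Delta)},
\]
and let $M$ be the largest of these numbers.

\begin{lemma}\label{lem:max}
If $F$ is $d$-small, then $M\ge432\,n^3ab$, and $M=\rho(\Gamma)$ for some component $\Gamma$ of $D_1$.
\end{lemma}

\begin{proof}
We have $R\cdot D=db$, while $R\cdot D_2\le2R^2\le18ab$ by \eqref{eq:D2}. Thus
\[
R\cdot D_1\ge(d-18a)b\ge432\,n^4ab.
\]
The degrees over $\Delta$ of the components of $D_1$ add up to at most $n$, so one of them has $\rho\ge432n^3ab$. A component of $D_2$ which dominates $\Delta$ has $\rho\le9ab$ by \eqref{eq:sub}, so it cannot attain the maximum.
\end{proof}

\section{Pairs of sheets}\label{sec:sheets}

We now combine the two previous sections to show that a correspondence of large weight cannot join different parts of the cover over $\Delta$.

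Assume that $F$ is $d$-small. Let $\Gamma$ be a component of $D_1$ with $\rho(\Gamma)=M$, as in Lemma \ref{lem:max}, and let
\[
\Gamma^\nu\xrightarrow{\ \varphi\ }\Delta'\longrightarrow\Delta
\]
be any factorization through a connected \'etale cover of $\Delta$.

\begin{theorem}\label{thm:sheets}
Let $Z$ be a correspondence of weight $\lambda\ge1/n$, and let $T\subset Z$ be an integral curve with $p_1(T)=\Gamma$. Then $p_2(T)=\Gamma$, and the two maps $\varphi\circ p_1,\ \varphi\circ p_2\colon T^\nu\to\Delta'$ are equal.
\end{theorem}

Before the proof, we record that smoothness of $\Delta$ alone would not suffice for our results.

\begin{example}\label{ex:special}
Let $d\ge4$ be even, let $q$ define a smooth conic, and let $\ell$ be a general linear form. For general forms $g$ and $h$ of degrees $d/2$ and $d-2$, the curve $\Delta$ defined by $f=g^2+qh$ is smooth. The quaternion class $\alpha=(q/\ell^2,f/\ell^d)$ has trivial residue along $\ell=0$, and also along the conic, where $f/\ell^d$ is a square. Its residue along $\Delta$ is the class of $q/\ell^2$. This is nontrivial, because the $d$ points $g=q=0$ are not collinear. So $\alpha$ is a nonzero element of $\Br(\bP^2\smallsetminus\Delta)$, and it is split by the quadric surface $z^2=q$. Here the conic is everywhere tangent to $\Delta$, and for $d>6$ it violates the inequality of Theorem \ref{thm:chen}.
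\end{example}

The argument has two steps. We first show that $T$ meets $E$ many times. We then show that, if the conclusion fails, all of these intersections lie above singular points of $D$.

\begin{proposition}\label{prop:many}
In the setting of Theorem \ref{thm:sheets}, let $m$ be the degree of $T$ over $\Delta$. Then $E\cdot T\ge216\,m\,n^2ab$.
\end{proposition}

\begin{proof}
By the projection formula, $R_1\cdot T=mM$ and $R_2\cdot T=m\,\rho(p_2(T))\le mM$. Since $\Gamma$ is not contained in $R$, Lemma \ref{lem:canonical} and \eqref{eq:adj} give
\[
T^2\ge md^2-3mM.
\]
Let $T_0$ be the projection of the class of $T$ to the orthogonal complement of $H_Z$. We have $H_Z\cdot T=md$, $H_Z^2=kn$ and $m\le kn$. Therefore
\[
-T_0^2=\frac{m^2d^2}{kn}-T^2\le3mM.
\]
By the Hodge index theorem, the intersection form is negative definite on the numerical classes orthogonal to $H_Z$. The Cauchy--Schwarz inequality and Proposition \ref{prop:corr} now yield
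\[
|E\cdot T-\lambda mM|=|(E-\lambda R_1)\cdot T_0|\le\sqrt{36kab\cdot3mM}\le m\sqrt{108\,nab\,M}.
\]
As $M\ge432n^3ab$, the right side is at most $mM/(2n)$. Since $\lambda\ge1/n$, we conclude that $E\cdot T\ge mM/(2n)\ge216\,m\,n^2ab$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sheets}]
The curve $T$ is not contained in $R_1$, and $E\le R_1$ by Lemma \ref{lem:E}. Suppose that $p_1$ maps every point of $T\cap E$ into $\Sing D$. Then Proposition \ref{prop:sing} gives
\[
E\cdot T\le\deg(T\to\Gamma)\sum_{x\in\Sing D}(\Gamma\cdot R)_x\le71\,m\,nab,
\]
contrary to Proposition \ref{prop:many}. So there is a point $y\in T^\nu$ above $E$ such that $x=p_1(y)$ is a smooth point of $D$.

As $y$ lies above $E$, we also have $p_2(y)=x$. Both $\Gamma$ and $p_2(T)$ are components of $D$ through the smooth point $x$, so they are equal, and $x$ has a single preimage in $\Gamma^\nu$. Thus $\varphi\circ p_1$ and $\varphi\circ p_2$ are two lifts of the same map $T^\nu\to\Delta$ to the \'etale cover $\Delta'$, and they agree at $y$. Since $T^\nu$ is connected, they coincide.
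\end{proof}

\section{Proofs of the main theorems and their applications}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
The statement depends only on the function field $F$ of $S$, since the components of $\pi^*\Delta$ that dominate $\Delta$ correspond to the extensions to $F$ of the valuation of $\Delta$. We argue by induction on $n=[F:F_0]$. The case $n=1$ is trivial. Every intermediate field $F_0\subset F_1\subset F$ is again $d$-small, because the Kodaira dimension and the geometric genus do not increase on passing to $F_1$, so that $a(F_1)\le a(F)$.

Let $n\ge2$, and take $S$ as in Section \ref{sec:covers}. Choose $\Gamma$ and an arbitrary factorization $\varphi\colon\Gamma^\nu\to\Delta'$ as in Section \ref{sec:sheets}. The component $\Gamma$ has multiplicity one. We must show that it is the only component dominating $\Delta$, and that $\Delta'\to\Delta$ has degree one.

Let $\widehat F$ be a Galois closure of $F/F_0$, with group $G$, and put $I=\Hom_{F_0}(F,\widehat F)$. Extend the valuation of $\Delta$ to $\widehat F$. The residue field is the function field of a smooth projective curve $\widehat\Delta$ which is Galois over $\Delta$, and the decomposition group $G_\Delta\subset G$ surjects onto $\Gal(\widehat\Delta/\Delta)$. Each $i\in I$ determines a component $\Gamma_i$ of $D$ dominating $\Delta$, together with a $\Delta$-morphism $x_i\colon\widehat\Delta\to\Gamma_i^\nu$. Every such pair arises from some $i$. Fix $i_0$ with $\Gamma_{i_0}=\Gamma$, put $\psi=\varphi\circ x_{i_0}\colon\widehat\Delta\to\Delta'$, and define
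\[
J=\{\,i\in I:\ \Gamma_i=\Gamma\ \text{ and }\ \varphi\circ x_i=\psi\,\}.
\]
This set is nonempty. It is stable under the preimage $G'\subset G_\Delta$ of the Galois group of $\psi$. We will prove that $J=I$.

By Lemma \ref{lem:weight} there is a correspondence $Z$ of weight at least $1/n$. It corresponds to an off-diagonal $G$-orbit in $I\times I$. We view this orbit as a directed graph on $I$, in which every vertex has $k$ outgoing and $k$ incoming edges. An edge $(i,j)$ gives an embedding $\C(Z)\subset\widehat F$. The center of our valuation on $Z$ is then a curve $T$, and $x_i,x_j$ are the composites of a map $\widehat\Delta\to T^\nu$ with the two projections. By Theorem \ref{thm:sheets}, $i\in J$ implies $j\in J$. So the $k|J|$ edges that start in $J$ also end in $J$, and they account for all the edges that end in $J$. Hence $J$ is a union of connected components of the graph.

The group $G$ permutes these connected components transitively, and each of them has at least two vertices. The set of components is therefore $\Hom_{F_0}(F_1,\widehat F)$ for an intermediate field $F_1\subsetneq F$. By induction, $F_1$ has a single valuation above $\Delta$, and it is unramified. If $C_1$ is the corresponding smooth projective curve, then
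\[
\Hom_{F_0}(F_1,\widehat F)=\Hom_\Delta(\widehat\Delta,C_1)
\]
as $G_\Delta$-sets. Again by induction, $C_1\to\Delta$ is surjective on fundamental groups. So the smooth curve $C_1\times_\Delta\Delta'$ is connected, which means that $G'$ acts transitively on $\Hom_\Delta(\widehat\Delta,C_1)$. Thus $J$ meets every component of the graph, and $J=I$.

It follows that $\Gamma$ is the only component of $D$ dominating $\Delta$. It also follows that $\varphi\circ x=\psi$ for every $\Delta$-morphism $x\colon\widehat\Delta\to\Gamma^\nu$. So $\psi$ is invariant under $\Gal(\widehat\Delta/\Delta)$, and $\Delta'\to\Delta$ has degree one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fibration}]
Suppose that the generic fiber has a point over a $d$-small field $F$. Take $S$ and $\Gamma$ as in Theorem \ref{thm:main2}. By the valuative criterion of properness, the point extends to a $\bP^2$-morphism $\Spec\cO_{S,\Gamma}\to X$. Let $x$ be the image of the closed point; it lies above the generic point of $\Delta$.

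A local equation of $\Delta$ is a uniformizer of $\cO_{S,\Gamma}$, so it does not belong to the square of the maximal ideal of $\cO_{X,x}$. Hence $f^*\Delta$ is regular at $x$. In particular $x$ lies on a single component $V$, which has multiplicity one and dominates $\Delta$. The ring $\cO_{V,x}$ is normal and contains $\C(\Delta)$, so it contains the algebraic closure of $\C(\Delta)$ in $\C(V)$. This field therefore embeds in $\C(\Gamma)$ over $\C(\Delta)$, which contradicts Theorem \ref{thm:main2}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The preimage of the discriminant $\Delta$ in $X$ is irreducible. Its normalization is a $\bP^1$-bundle over the connected \'etale double cover of $\Delta$ which parametrizes the lines in the singular fibers. So Corollary \ref{cor:fibration} applies. The generic fiber has a point over $F=\C(S)$, hence $F$ is not $d$-small:
\[
a(F)>\frac{d}{450\,n^4}\ge1.
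\]
By the definition of $a(F)$, the surface $S$ is of general type and $p_g(S)=a(F)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:brauer}]
Since $\Delta$ is smooth and $\Br(\bP^2)=0$, the residue map embeds $\Br(\bP^2\smallsetminus\Delta)$ in $\oH^1(\Delta,\Q/\Z)$; see \cite[Section 3.7]{CTS}. Let $\alpha$ be a nonzero class, and take $\Gamma$ as in Theorem \ref{thm:main2}. As $\Gamma$ has multiplicity one, the residue of $\alpha_F$ along $\Gamma$ is the pullback of the residue of $\alpha$. It is nonzero by Theorem \ref{thm:main2}(2), so $\alpha_F\ne0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:surface}]
Take $X\to\bP^2$ as in Theorem \ref{thm:main} with $d=450N^4$. Let $Y$ be its restriction to the generic line through a fixed point outside the discriminant. This is a smooth conic bundle surface over $\C(t)$ with $d$ singular geometric fibers. By Tsen's theorem, every smooth fiber over a rational point is a projective line, so rational points are Zariski dense in $Y$.

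A geometrically integral curve in $Y$ of degree $n\le N$ over $\bP^1$ spreads out to a multisection of $X$ of degree $n$. If the curve had geometric genus at most one, this multisection would be covered by rational or elliptic curves. It would then not be of general type, contrary to Theorem \ref{thm:main}.
\end{proof}

\end{document}
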